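\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\sP}{\mathsf P}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Logarithmic delocalization of the six-vertex height function\\ at non-zero slope and for $\bc<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the six-vertex model on the square torus with weights $\mathbf a=\mathbf b=1$ and $\bc>0$. For every $\bc\ge1$ and every non-zero slope in $(-1,1)^2$, we prove that the variance of the height function grows at least logarithmically. This includes $\bc>2$, where the surface of slope zero is localized. At slope zero, we extend the two-sided logarithmic bounds of Duminil-Copin, Karrila, Manolescu and Oulamara from $1\le\bc\le2$ to the optimal range $0<\bc\le2$.
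\end{abstract}

\section{Introduction}

\subsection{Motivation}

Duminil-Copin, Karrila, Manolescu and Oulamara \cite{DKMO} proved that the height function of the balanced six-vertex model on the $N\times N$ torus has logarithmic variance when $1\le\bc\le2$; see also \cite{GL}. The variance is bounded when $\bc>2$ \cite{GP}. Among the questions raised in \cite{DKMO} are the case of a non-zero slope and the case $\bc<1$, in which the FKG inequality fails.

Much has since been learned at slope zero. In the full plane, convergence to the Gaussian free field (GFF) was proved for $\sqrt3\le\bc\le2$ in \cite{DKLM}, and for $0<\bc\le2$ in the preprint \cite{OAI}. For $\bc\ge1$, it is transferred to simply connected domains in \cite{ADHLM}. The plane state of \cite{OAI} is obtained by first sending one side of the torus to infinity, which selects one eigenvector of the transfer matrix. The square torus involves a trace over all eigenvectors, and none of these results applies to it when $\bc<1$.

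Less is known at non-zero slope. Sheffield \cite{She} proved delocalization, without a rate, for a class of models containing square ice. Logarithmic variance is known at $\bc=\sqrt2$ through dimers \cite{KOS}, and in a small neighbourhood of that point \cite{GMT}; see \cite{OS} for solid-on-solid models at high temperature. The preprint \cite{Rig} proposes an adaptation of the crossing estimates of \cite{DKMO} to sloped boundary conditions. We have not verified its arguments and do not use them.

\subsection{Definitions and main results on the torus}

Let $N\ge4$ be even, index the faces of the torus $\bbT_N$ by $(\bbZ/N\bbZ)^2$, and write $d$ for the graph distance between faces. A \emph{six-vertex configuration} is an orientation of the edges with two incoming arrows at each vertex. Its lift to the plane defines a \emph{height function} $h:\bbZ^2\to\bbZ$, up to an additive constant, by requiring the face on the left of each arrow to be one unit higher than the face on its right. We have
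\[
h(x+N\be_i)=h(x)+W_i\qquad(i=1,2)
\]
for some $W\in(2\bbZ)^2$, called the \emph{winding}. A vertex has weight $\bc$ if both pairs of diagonally opposite faces around it have equal heights, and weight $1$ otherwise. The weight of a configuration is the product of its vertex weights.

Let $\bbP$ be the corresponding probability measure, $Z$ its partition function, and $\bbP^w=\bbP[\,\cdot\mid W=w]$. The \emph{slope} of $\bbP^w$ is $s=w/N$. By translation invariance, $\bbE^w[h(x)-h(y)]=s\cdot(x-y)$. The variance of $h(x)-h(y)$ under $\bbP^w$ depends only on $x$ and $y$ modulo $N$. The balanced measure of \cite{DKMO} is $\bbP^0$.

\begin{theorem}[Non-zero slope]\label{thm:slope}
Let $\bc\ge1$ and $\varepsilon>0$. There are $c,d_0>0$, depending only on $\bc$ and $\varepsilon$, such that whenever $\varepsilon\le\|w\|_\infty/N\le1-\varepsilon$ and $d(x,y)\ge d_0$,
\[
\Var^w\big(h(x)-h(y)\big)\ge c\log d(x,y).
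\]
\end{theorem}

Height increments are bounded local functions, so this bound passes to every subsequential infinite-volume limit with slope in $(-1,1)^2\setminus\{0\}$.

\begin{theorem}[Zero slope]\label{thm:flat}
Let $0<\bc\le2$. There are $c,C>0$, depending only on $\bc$, such that whenever $d(x,y)\ge2$,
\[
c\log d(x,y)\le\bbE^0\big[(h(x)-h(y))^2\big]\le C\log d(x,y).
\]
\end{theorem}

For $1\le\bc\le2$, this is \cite[Theorem~1.1]{DKMO}. We prove it for $0<\bc<\sqrt2$, independently of that paper.

\subsection{Core ideas of the proofs}

Theorem~\ref{thm:slope} is modelled on Mermin's argument against two-dimensional crystals \cite{Mer}. That argument needs a continuous symmetry, which an integer-valued surface lacks. We replace the symmetry by a conserved current, derived from Sutherland's infinitesimal form of the Yang--Baxter equation \cite{Sut}. The resulting bound is of order $\kappa^2\log d$, where $\kappa$ is a drift, and we use monotonicity to show that $\kappa$ is bounded below at non-zero slope. Related irreversible dynamics on the torus appear in \cite{BB,NP}; in \cite{BB} their drift is conjectured to be non-trivial.

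For Theorem~\ref{thm:flat}, we first bound the momentum of every eigenvector of the transfer matrix by its energy. The proof uses the inversion relation of Stroganov and Baxter \cite{Str,Bax}, with an error controlled by fusion \cite{KR}. The joint spectrum of transfer matrix and shift is also central in \cite{DKLM}, and eigenvalues are treated as bounded analytic functions, in infinite volume, in \cite{OAI}. Our estimate yields an infrared bound in the sense of \cite{FSS}, and hence the upper bound on the variance.

For the lower bound, we insert a source and a sink of arrows. A Lieb--Schultz--Mattis argument \cite{LSM,AN} shows that their correlation decays at most polynomially. Reflection positivity shows that it would decay faster if the height were nearly flat on most scales. The FKG inequality is replaced by a switching lemma for two copies of the model, which is the \emph{windability} of \cite{McQ,CLL}; compare \cite{vEL} for the XY model.

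\subsection{Further questions}

We do not prove a logarithmic upper bound at non-zero slope, and we do not treat sloped boundary conditions in planar domains. Non-zero slopes with $\bc<1$, and weights $\mathbf a\ne\mathbf b$, are also left open. Finally, we do not identify the constants in Theorem~\ref{thm:flat}.

\subsection*{Organization of the paper}

Section~\ref{sec:basic} collects general tools, and Section~\ref{sec:slope} proves Theorem~\ref{thm:slope}. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two bounds of Theorem~\ref{thm:flat}; they do not depend on Section~\ref{sec:slope}. Constants $c,C>0$ may change from line to line and never depend on $N$.

\section{Basic properties}\label{sec:basic}

The weights are invariant under the symmetries of the lattice and under $h\mapsto-h$. We write $V(z)=\bbE^0[(h(z)-h(0))^2]$.

\subsection{Reflection positivity}

Cut the torus along two opposite rows of faces, through the midpoints of the vertical edges in these rows. The two halves are exchanged by a reflection $\theta$, which we let act on configurations by reflecting and then reversing all arrows. This action preserves weights and fixes the arrows on the cut.

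For a set $A$ of configurations in one half, let $Z_A(\xi)$ be the total weight of those with arrows $\xi$ on the cut. For $B$ in the other half, put $\langle A,B\rangle=Z^{-1}\sum_\xi Z_A(\xi)Z_B(\xi)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:RP}\tag{RP}
\langle A,B\rangle^2\le\langle A,\theta A\rangle\,\langle\theta B,B\rangle .
\end{equation}
The same holds for columns.

\begin{lemma}\label{lem:RP}
Let $\bc>0$.
\begin{enumerate}
\item[(i)] If an event $A$ depends only on the height increments in a translate of $\{0,\dots,N/2\}^2$, then $\bbP[A,W=w]\le\bbP[A,W=0]^{1/4}$ for all $w$.
\item[(ii)] If $0\le r\le z_1\le N/2$, then $V(z)\ge\frac12V(2r\be_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut along the bottom and top rows of the square. Refine $Z_A(\xi)$ to $Z_A(\xi,k)$ by prescribing the height increment $k$ across the half along a fixed column, and let $Z_*$ be the same quantity without the constraint $A$. Then
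\[
Z\,\bbP[A,W=w]=\sum_{\xi,k}Z_A(\xi,k)Z_*(\xi,k-w_2),
\]
where $\xi$ is restricted to have horizontal winding $w_1$. Cauchy--Schwarz gives $\bbP[A,W=w]\le\bbP[A,W=(w_1,0)]^{1/2}$. Now repeat with columns.

(ii) Let $\theta$ be the reflection in column $0$, and take $x=(-r,0)$ and $y=x+z$. Under $\bbP^0$, given the heights on columns $0$ and $N/2$, the two halves are independent and have mirror-image laws. Hence
\[
0\le2\,\bbE^0\big[(h(x)-h(\theta y))(h(\theta x)-h(y))\big]=2V(z)-V(x-\theta x)-V(y-\theta y).\qedhere
\]
\end{proof}

\subsection{Monotonicity and concentration}

Assume here that $\bc\ge1$. Height functions with $h(x)\equiv x_1+x_2\pmod2$ and a given winding, on a torus or a cylinder, form a distributive lattice under pointwise minimum and maximum. The weight of a vertex equals $\bc$ raised to the power
\[
1-\tfrac14(h_{NE}-h_{SW})^2-\tfrac14(h_{NW}-h_{SE})^2,
\]
where the subscripts denote the four surrounding faces. The weight $\mathsf m$ is therefore log-supermodular, and the four functions theorem \cite{AD} gives
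\begin{equation}\label{eq:AD}\tag{AD}
\mathsf m(X)\,\mathsf m(Y)\le\mathsf m(X\wedge Y)\,\mathsf m(X\vee Y)
\end{equation}
for finite sets $X,Y$. Here $X\wedge Y=\{h\wedge h':h\in X,h'\in Y\}$, and similarly for $\vee$. In particular, raising the prescribed heights on a set of faces raises the conditional law stochastically.

The next lemma is the martingale estimate of \cite{CEP}.

\begin{lemma}\label{lem:azuma}
For $z\in\bbZ^2\setminus\{0\}$ and $t>0$, we have $\bbP^w[|h(z)-h(0)-s\cdot z|\ge t]\le2e^{-t^2/(2|z|_1)}$.
\end{lemma}

\begin{proof}
Set $h(0)=0$ and reveal the heights along a shortest path from $0$ to $z$. At each step there are at most two possibilities $\zeta,\zeta'$ for the revealed data, and $\zeta\le\zeta'\le\zeta+2$. The corresponding conditional means of $h(z)$ thus differ by at most $2$. Apply the Azuma--Hoeffding inequality.
\end{proof}

\section{From a conserved current to delocalization}\label{sec:slope}

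Throughout this section $\bc\ge1$. By symmetry, assume that $s_2\ge\varepsilon$ and $\|s\|_\infty\le1-\varepsilon$. Constants depend only on $\bc$ and $\varepsilon$. By Lemma~\ref{lem:azuma},
\begin{equation}\label{eq:run}
\bbP^w[h\text{ is monotone on a given horizontal or vertical segment of length }r]\le2e^{-\varepsilon^2r/2}.
\end{equation}

A \emph{row} is a function $\xi:\bbZ\to\bbZ$ with steps $\pm1$ and $\xi(j+N)=\xi(j)+w_1$. Let $Z(\xi,\zeta)$ be the total weight of height functions on the cylinder of circumference and height $N$, with horizontal winding $w_1$, which equal $\xi$ on row $0$ and $\zeta$ on row $N$. By reflection, $Z(\xi,\zeta)=Z(\zeta,\xi)$. The partition function of $\bbP^w$ is $Z^w=\sum_{\xi(-1)=1}Z(\xi,\xi+w_2)$.

If $\xi$ has a local minimum at $0$, let $\xi^\uparrow$ be obtained by adding $2$ on $N\bbZ$. Define the \emph{drift}
\begin{equation}\label{eq:kappa}
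\kappa=\frac1{Z^w}\sum_{\xi(0)=0,\ \xi(\pm1)=1}\Big(Z(\xi^\uparrow,\xi+w_2)-Z(\xi,\xi^\uparrow+w_2)\Big).
\end{equation}
Finally, put $\tilde h(x)=h(x)-s\cdot x$, which is a function on the torus.

\begin{proposition}[Conserved current]\label{prop:current}
There is a centred random variable $D_0$ such that, with $D_x$ denoting its translate by $x$, the functions
\[
\Gamma(z)=\bbE^w[D_0D_z],\qquad\Xi(z)=\bbE^w\big[D_0\,(\tilde h(z)-\tilde h(-\be_1))\big]
\]
satisfy $|\Gamma(z)|+|\Xi(z)|\le Ce^{-cd(0,z)}$, $\ \sum_z\Gamma(z)=0$ and $\sum_z\Xi(z)=-2\kappa$.
\end{proposition}

\begin{proposition}[Positive drift]\label{prop:drift}
For $N$ large enough, $\kappa\ge c$.
\end{proposition}

We first deduce the theorem from these two statements.

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Write $d=d(x,y)\le N$ and set
\[
\varphi(u)=\Big(1-\frac{\log(1+d(u,x))}{\log(1+d)}\Big)_+,\qquad D(\varphi)=\sum_u\varphi(u)D_u .
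\]
The function $\varphi$ has Lipschitz constant and Dirichlet energy at most $C/\log d$. Since $\sum_z\Gamma(z)=0$,
\[
\bbE^w[D(\varphi)^2]=-\tfrac12\sum_z\Gamma(z)\sum_u(\varphi(u+z)-\varphi(u))^2\le\frac C{\log d}\sum_z|\Gamma(z)|\,d(0,z)^2\le\frac{C}{\log d}.
\]
Since $\varphi(x)=1$ and $\varphi(y)=0$,
\[
\bbE^w\big[D(\varphi)(\tilde h(x)-\tilde h(y))\big]=\sum_z\Xi(z)\big(\varphi(x-z)-\varphi(y-z)\big)=-2\kappa+O(1/\log d).
\]
For large $d$, Cauchy--Schwarz gives $\Var^w(h(x)-h(y))\ge c\kappa^2\log d$.
\end{proof}

\subsection{Construction of the current}

Fix a column $i$ and the heights outside it, and write $l_y=h(i-1,y)$ and $r_y=h(i+1,y)$. There are two values of $h(i,y)$ at distance $1$ from both $l_y$ and $r_y$ if $l_y=r_y$, in which case we call $y$ \emph{free}. Otherwise there is one.

For such values $m$ at $(i,y)$ and $m'$ at $(i,y+1)$, let $K_y(m,m')$ be the product of the weights of the two upper corners of $(i,y)$, or $0$ if $|m-m'|\ne1$. Define
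\[
\eta_y=\begin{pmatrix}0&1\\1&0\end{pmatrix}\ \text{ if $y$ is free},\qquad\eta_y=1-\frac{\bc^2}2\ \text{ otherwise}.
\]
For a vertex $v$, let $B_v=\frac14(h_{NE}-h_{SW})^2-\frac14(h_{NW}-h_{SE})^2$. For a face $x$ with upper-left corner $v$ and upper-right corner $v'$, let
\[
b(x)=\tfrac{\bc^2}2(B_v-B_{v'}).
\]
Write $K_y^b$ for the matrix $K_y$ with each entry multiplied by the corresponding value of $b(i,y)$.

\begin{lemma}[Sutherland's identity]\label{lem:suth}
We have $K_y\eta_{y+1}-\eta_yK_y=K_y^b$.
\end{lemma}

\begin{proof}
The identity is preserved by $h\mapsto-h$. It is also preserved by the reflection exchanging the two levels, which transposes $K_y$ and changes the sign of $b$. This leaves three cases. We list heights in decreasing order.

If $l_y=r_y=0$ and $l_{y+1}=r_{y+1}=1$, then $K_y=\left(\begin{smallmatrix}1&\bc^2\\0&1\end{smallmatrix}\right)$, and both sides equal $\operatorname{diag}(\bc^2,-\bc^2)$.

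If $l_y=r_y=0$ and $l_{y+1}=-r_{y+1}=1$, then $K_y=(\bc,\bc)^{\mathsf T}$, and both sides equal $-\frac{\bc^2}2K_y$.

If neither level is free, the two vertices have the same type, and both sides vanish.
\end{proof}

We want to represent the insertion of $\eta_y$ by a random variable. This cannot always be done locally where the surface is steep, so we do it only at certain faces. Call $x=(i,y)$ \emph{regular} if $l_{y-1}=l_{y+1}$. As $|w_2|<N$, each column has at least two regular faces. For regular $x$, set
\[
J(x)=\frac{(K_{y-1}\eta_yK_y)(m,m')}{(K_{y-1}K_y)(m,m')},\qquad\text{where }m=h(x-\be_2),\ m'=h(x+\be_2).
\]
Note that $|J(x)|\le C$. Moreover, every non-zero entry of $K_{y-1}\eta_yK_y$ corresponds to a positive entry of $K_{y-1}K_y$. This is clear if $y$ is not free. If $y$ is free, it holds because the value $l_{y+1}$ at $x$ is compatible with all values of $m$ and $m'$. Thus, in any sum over the height at $x$, multiplying by $J(x)$ is the same as inserting $\eta_y$ between $K_{y-1}$ and $K_y$.

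Let $\ell(x)$ be the least $\ell\ge1$ for which $x+\ell\be_2$ is regular. Define
\[
D_x=J(x+\ell(x)\be_2)-J(x)-\sum_{j=0}^{\ell(x)-1}b(x+j\be_2)
\]
if $x$ is regular, and $D_x=0$ otherwise.

\begin{proof}[Proof of Proposition~\ref{prop:current}]
The regularity of $x=(i,y)$ and the value $\ell=\ell(x)$ are determined by column $i-1$. We claim that
\begin{equation}\label{eq:centred}
\bbE^w[D_x\mid\text{heights outside }\{x,\dots,x+\ell\be_2\}]=0 .
\end{equation}
Indeed, for regular $x$, the conditional partition function is $\tr(K_y\cdots K_{y+\ell-1}Q)$, where $Q$ contains the remaining weights. The two terms $J$ insert $\eta_{y+\ell}$ after, and $\eta_y$ before, the product $K_y\cdots K_{y+\ell-1}$. The term $b(x+j\be_2)$ replaces $K_{y+j}$ by $K_{y+j}^b$. By Lemma~\ref{lem:suth}, the total telescopes to $0$.

We have $|D_x|\le C\ell(x)$. By \eqref{eq:run}, $D_x$ is bounded in $L^2$, and $D_x^{(r)}=D_x\ind_{\ell(x)\le r}$ satisfies $\|D_x-D_x^{(r)}\|_2\le Ce^{-cr}$. The variable $D_x^{(r)}$ depends only on faces within distance $r+2$ of $x$. By \eqref{eq:centred}, it is orthogonal to every function of the heights outside $\{x,\dots,x+r\be_2\}$. Taking $r=\lfloor d(0,z)/3\rfloor$, and using $|\tilde h(z)-\tilde h(-\be_1)|\le2d(0,z)+2$, we obtain the decay of $\Gamma$ and $\Xi$.

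On each column the terms $J$ cancel, so that $\sum_yD_{(i,y)}=-\sum_yb(i,y)$. The sum of $b$ along each row vanishes. Hence $\sum_xD_x=0$, and $\sum_z\Gamma(z)=0$.

For the last identity, normalize $h(-\be_1)=1$. By \eqref{eq:centred}, $\Xi$ vanishes outside column $0$, and $\Xi(0,y)=\bbE^w[D_0(h(0,y)-h(-1,y))]$. Translation invariance gives
\[
\sum_z\Xi(z)=\sum_y\bbE^w[D_{(0,y)}h(0)]=-\sum_y\bbE^w[b(0,y)h(0)].
\]
Fix the heights outside column $0$. Let $\mathbf K=K_0\cdots K_{N-1}$, identifying the value $m+w_2$ at level $N$ with the value $m$ at level $0$. Let $H$ be the diagonal matrix of values of $h(0)$. By Lemma~\ref{lem:suth},
\[
\sum_{y=0}^{N-1}\tr(HK_0\cdots K_y^b\cdots K_{N-1})=\tr\big((\eta_0H-H\eta_0)\mathbf K\big).
\]
This equals $2(\mathbf K(2,0)-\mathbf K(0,2))$ if level $0$ is free, and $0$ otherwise. Multiply by the weights of the other vertices, sum over the outside heights and divide by $Z^w$. The result is $2\kappa$, by \eqref{eq:kappa}.
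\end{proof}

\subsection{Positivity of the drift}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Fix a row $\xi$. Let $\Omega^\pm$ be the set of height functions on the cylinder with bottom row $\xi$ and top row $\xi\pm w_2$, and let $\sP^\pm$ be the corresponding probability measure. Both sets have weight $Z_\xi=Z(\xi,\xi+w_2)$. Under $\bbP^w$, given that row $0$ equals $\xi$, the configuration read upwards has law $\sP^+$, and read downwards it has law $\sP^-$. Put
\[
A_j=\{h(j,1)=\xi(j)-1\},\qquad\delta_j=\sP^-[A_j]-\sP^+[A_j].
\]
Then $0\le\delta_j\le1$ by monotonicity. Averaging over $\xi$ gives
\begin{equation}\label{eq:meandelta}
\bbE^w[\delta_j]=\tfrac{1+s_2}2-\tfrac{1-s_2}2=s_2\ge\varepsilon .
\end{equation}

\emph{Step 1: the drift controls $\delta_j$ at local minima.}
Suppose that $\xi(0)=0$ and $\xi(\pm1)=1$. Define $\Omega^\pm_\uparrow$ like $\Omega^\pm$, with the same top row but with bottom row $\xi^\uparrow$. Set $r^\pm=\mathsf m(\Omega_\uparrow^\pm)/Z_\xi$ and $q^\pm=\sP^\pm[A_0^c]$. Since $Z(\xi,\xi^\uparrow+w_2)=Z(\xi^\uparrow,\xi-w_2)$, the summand in \eqref{eq:kappa} is $Z_\xi(r^+-r^-)$.

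On $\Omega_\uparrow^-$ we have $h(0,1)\ge1$. So \eqref{eq:AD}, applied to $\Omega_\uparrow^-$ and $\Omega^+\cap A_0^c$, yields $r^-q^+\le q^-r^+$. Raising $h(0)$ by $2$ maps $\Omega^+\cap A_0^c$ injectively into $\Omega_\uparrow^+$ and changes two vertex weights, whence $r^+\ge\bc^{-2}q^+$. Also $q^+>0$, as one sees from functions of the form $\xi(j)+g(y)$. Therefore
\[
r^+-r^-\ge\frac{r^+}{q^+}(q^+-q^-)\ge\bc^{-2}\delta_0 .
\]
By translation invariance, for every $j$,
\begin{equation}\label{eq:step1}
\kappa\ge\bc^{-2}\,\bbE^w\big[\delta_j\ind_{\{j\text{ is a local minimum of }\xi\}}\big].
\end{equation}

\emph{Step 2: descent to a local minimum.}
For arbitrary $\xi$, let $j_*$ be a local minimum reached from $0$ by steps along which $\xi$ decreases. The Lipschitz constraint gives $A_{j_*}\subset A_0$. Applying \eqref{eq:AD} to $\Omega^-\cap A_0$ and $\Omega^+\cap A_{j_*}$, we get $\sP^-[A_0]\sP^+[A_{j_*}]\le\sP^-[A_{j_*}]\sP^+[A_0]$. It follows that
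\begin{equation}\label{eq:step2}
\delta_{j_*}\ge\sP^-[A_0]\,\delta_{j_*}\ge\sP^-[A_{j_*}]\,\delta_0 .
\end{equation}

\emph{Step 3: finite energy.}
We claim that for $\vartheta>0$, $R\ge1$ and $N>2R+3$,
\begin{equation}\label{eq:step3}
\bbP^w\big[\sP^-[A_0]<\vartheta\big]\le Ce^{-cR}+C_R\,\vartheta .
\end{equation}
By Lemma~\ref{lem:azuma}, with probability at least $1-Ce^{-cR}$ we have $h(z)\le h(0)-1+|z+\be_2|_1$ for all $z\in\bbZ^2\setminus[-R,R]^2$. On this event, replace $h$ in $[-R,R]^2$ by its minimum with the right-hand side, and repeat the change periodically. The new height function has the same winding and the same row $0$, and satisfies $h(-\be_2)=h(0)-1$. The number of preimages and the ratio of weights are bounded in terms of $R$. For any set $\mathcal S$ of rows, we conclude that
\[
\bbP^w[\xi\in\mathcal S]\le Ce^{-cR}+C_R\,\bbE^w\big[\ind_{\xi\in\mathcal S}\,\sP^-[A_0]\big],
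\]
which implies \eqref{eq:step3}.

\emph{Conclusion.}
By \eqref{eq:run}, choose $R_1$ with $\bbP^w[|j_*|>R_1]\le\varepsilon/4$. By \eqref{eq:step3}, choose $\vartheta>0$ such that, for large $N$, we have $\min_{|j|\le R_1}\sP^-[A_j]\ge\vartheta$ with probability at least $1-\varepsilon/4$. Summing \eqref{eq:step1} over $|j|\le R_1$, and using \eqref{eq:step2} and \eqref{eq:meandelta}, gives $(2R_1+1)\bc^2\kappa\ge\vartheta\varepsilon/2$.
\end{proof}

\section{From free energy to an infrared bound}\label{sec:upper}

For the rest of the paper $0<\bc<\sqrt2$, and constants depend only on $\bc$. Write
\[
\bc=2\cos(\gamma/2),\qquad\gamma\in(\pi/2,\pi),\qquad\mu=\pi-\gamma,\qquad\beta=\mu/\gamma\in(0,1).
\]
Let $Z_{L,M}$ be the partition function of the $L\times M$ torus, with $L$ and $M$ even. We use one result obtained by the Bethe ansatz, namely Lieb's formula for the free energy, which is proved in \cite{DKKMT}:
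\begin{equation}\label{eq:lieb}
f:=\lim_{L\to\infty}\lim_{M\to\infty}\frac{\log Z_{L,M}}{LM}=\int_{\mathbb R}\frac{\tanh(\gamma t)\sinh(\mu t)}{2t\sinh(\pi t)}\,dt .
\end{equation}

\subsection{The spectrum of the transfer matrix}

Let $T$ be the row-to-row transfer matrix, acting on the space $(\bbC^2)^{\otimes N}$ spanned by the arrow configurations in a row of faces. It is real and symmetric, it commutes with the cyclic shift, and $Z=\tr T^N$.

\begin{proposition}\label{prop:spec}
For large $N$, there are a number $\bar\lambda>0$ and an orthonormal basis of joint eigenvectors of $T$ and the shift, with eigenvalues $\lambda_j$ and $e^{iP_j}$, such that the energies $E_j=\log(\bar\lambda/|\lambda_j|)$ lie in $(0,\infty]$ and satisfy
\begin{gather}
|e^{iP_j}-\sgn\lambda_j|\le CE_j\qquad\text{for all }j,\label{eq:cone}\\
\sum_{j:\,E_j>C_1N^{-\beta}}|\lambda_j|^M\bar\lambda^{N-M}\le Ze^{-N^{1-\beta}}\qquad\text{for }\tfrac34N\le M\le N.\label{eq:thermal}
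\end{gather}
\end{proposition}

We call $j$ \emph{low} if $E_j\le C_1N^{-\beta}$.

\begin{proof}
We work with an arbitrary even width $L\ge4$. For $u\in\bbC$, let
\[
R(u)=\begin{pmatrix}\mathsf a&0&0&0\\0&\mathsf b&\mathsf c&0\\0&\mathsf c&\mathsf b&0\\0&0&0&\mathsf a\end{pmatrix},\qquad
\begin{aligned}\mathsf a&=\sin(\gamma-u)=\sin(u+\mu),\\\mathsf b&=\sin u,\qquad\mathsf c=\sin\mu,\end{aligned}
\]
and $T(u)=\tr_0R_{0L}(u)\cdots R_{01}(u)$, where $0$ labels an auxiliary copy of $\bbC^2$. We recall the standard facts \cite{Bax} that the matrices $T(u)$ commute, that $T(u)^*=T(\gamma-\bar u)$ and $T(u+\pi)=T(u)$, that $T(0)/\mathsf c^L$ is the shift, and that $T(\gamma/2)=\sin^L(\gamma/2)\,T$. In particular there is a joint orthonormal eigenbasis. Fix a vector in it, with eigenvalue $\Lambda(u)$.

\emph{Step 1: the inversion relation.}
Put $\mathsf b'=\sin(u-\mu)$, and define $Y$ by $\Lambda(u)\Lambda(u-\mu)=(\mathsf{ab}')^L(1+Y(u))$. We claim that
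\begin{equation}\label{eq:Y}
|Y(u)|\le3\,\big|\tan\tfrac{\pi u}{2\mu}\big|^L\qquad\text{for }|\Re u|\le\mu/2 .
\end{equation}
The matrix $T(u)T(u-\mu)$ is the trace, over two auxiliary spaces $0$ and $0'$, of the product over $j$ of the matrices $\mathsf M=R_{0j}(u)R_{0'j}(u-\mu)$. The matrix $\mathsf M$ commutes with the reversal of all three spins and multiplies $|{\uparrow\uparrow\uparrow}\rangle$ by $\mathsf{ab}$. If $v_1,v_2,v_3$ have a single down spin, in position $0,0',j$ respectively, then
\[
\mathsf Mv_1=\mathsf b^2v_1+\mathsf{bc}\,v_3,\quad
\mathsf Mv_2=\mathsf c^2v_1+\mathsf{ab}'v_2+\mathsf{bc}\,v_3,\quad
\mathsf Mv_3=\mathsf b'\mathsf c\,v_1+\mathsf{ac}\,v_2+\mathsf{bb}'v_3 .
\]
We have $\mathsf b^2-\mathsf c^2=\mathsf{ab}'$ and $\mathsf a+\mathsf b'=2\mathsf b\cos\mu$. Hence $\mathsf M$ acts as the scalar $\mathsf{ab}'$ on $(|{\downarrow\uparrow}\rangle-|{\uparrow\downarrow}\rangle)\otimes\bbC^2$. On the quotient $\bbC^3\otimes\bbC^2$, after rescaling the middle basis vector of $\bbC^3$, it acts as $\mathsf b\widehat{\mathsf M}$. Here $\widehat{\mathsf M}$ is the direct sum of two copies of $(\mathsf a)$ and two copies of
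\[
\begin{pmatrix}\mathsf b&g\\g&\mathsf b'\end{pmatrix},\qquad g=\mathsf c\sqrt{2\cos\mu}\in\mathbb R .
\]
Taking the auxiliary trace, we find $|Y|\le3\big(|\mathsf b|\,\|\widehat{\mathsf M}\|/|\mathsf{ab}'|\big)^L$.

When $\Re u=\mu/2$, we have $\mathsf b'=-\bar{\mathsf b}$ and $|\mathsf b|^2+g^2=|\mathsf a|^2$. So $\widehat{\mathsf M}/|\mathsf a|$ is unitary and $|Y|\le3$. The same bound holds when $\Re u=-\mu/2$, because $\Lambda(u-\mu)=\overline{\Lambda(-\bar u)}$ implies $Y(-\bar u)=\overline{Y(u)}$. Between these lines, $Y$ is bounded and analytic, with a zero of order at least $L$ at $0$. The map $\tan(\pi u/2\mu)$ sends this strip conformally onto the unit disc, so the Schwarz lemma proves \eqref{eq:Y}.

\emph{Step 2: normalization.}
For $|\Re u|<\gamma$, define
\[
\rho(u)=\sin(u+\mu)\exp\int_{\mathbb R}\frac{\sinh(2ut)\sinh(\mu t)}{2t\cosh(\gamma t)\sinh(\pi t)}\,dt .
\]
The classical integral
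\[
\int_{\mathbb R}\frac{\sinh(At)\sinh(Bt)}{t\sinh(\pi t)}\,dt=\log\frac{\cos\frac{A-B}2}{\cos\frac{A+B}2}\qquad(|A|+|B|<\pi),
\]
with $A=2u-\gamma$ and $B=\mu$, shows that $\rho(\gamma-u)=\rho(u)$. Thus $\rho$ extends analytically, without zeros, to $-\mu<\Re u<\gamma+\mu$. The real part of the integral defining $\rho$ is bounded for $0\le\Re u\le\gamma/2$. Consequently $|\rho(u)|\ge ce^{|\Im u|}$ on the strip $\Sigma=\{0\le\Re u\le\gamma\}$.

Set $\psi=\Lambda/\rho^L$. This function is analytic, and it is bounded on $\Sigma$ because $\Lambda$ is a trigonometric polynomial of degree at most $L$. If $\lambda$ and $e^{iP}$ are the eigenvalues of $T$ and the shift, then by \eqref{eq:lieb},
\[
\psi(0)=e^{iP},\qquad\psi(\gamma/2)=\lambda e^{-fL},\qquad\psi(\gamma-\bar u)=\overline{\psi(u)} .
\]
Since $\rho(u)\rho(-u)=-\mathsf{ab}'$ and $L$ is even, we also have
\begin{equation}\label{eq:inv}
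\psi(u)\,\overline{\psi(-\bar u)}=1+Y(u)\qquad\text{for }|\Re u|\le\mu/2 .
\end{equation}

Let $\Phi$ map the unit disc conformally onto the interior of $\Sigma$, with $\Phi(0)=\gamma/2$. By \eqref{eq:Y} and \eqref{eq:inv}, the mean of $\log^+|\psi\circ\Phi|$ on the unit circle is at most
\[
C\int_0^\infty\big(\tanh\tfrac{\pi v}{2\mu}\big)^Le^{-\pi v/\gamma}\,dv\le C\int_0^1e^{-2Lt}t^{\beta-1}\,dt\le C_0L^{-\beta}=:\epsilon_L .
\]
By subharmonicity, $|\lambda|\le e^{fL+\epsilon_L}$. Take $\bar\lambda=e^{fL+2\epsilon_L}$, so that
\[
E=2\epsilon_L-\log|\psi(\gamma/2)|\ge\epsilon_L .
\]

\emph{Step 3: proof of \eqref{eq:cone}.}
Let $Q=\{-\mu/4<\Re u<3\gamma/4,\ |\Im u|<1\}$. On the part of $Q$ where $|\Re u|\le\mu/4$, we have $|Y|\le3e^{-cL}$. By \eqref{eq:inv}, $\psi$ has no zero there when $L$ is large. If $\psi$ has a zero elsewhere in $Q$, then Jensen's formula for $\psi\circ\Phi$ gives $E\ge c$, and \eqref{eq:cone} is trivial. We may therefore assume that $\log|\psi|$ is harmonic on $Q$.

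By subharmonicity, the area mean over the disc of $\log^+|\psi\circ\Phi|$ is at most $\epsilon_L$, and that of $\log|\psi\circ\Phi|$ is at least $\log|\psi(\gamma/2)|$. So the area mean of $\big|\log|\psi\circ\Phi|\big|$ is at most $E$, and $\int_{Q\cap\Sigma}\big|\log|\psi|\big|\le CE$. By \eqref{eq:inv} and $e^{-cL}\le CE$, the same bound holds for the integral over $Q$. Interior gradient estimates now give $|\psi'/\psi|\le CE$ on $[0,\gamma/2]$. The arguments of $\psi(0)$ and $\psi(\gamma/2)$ thus differ by at most $CE$.

\emph{Step 4: proof of \eqref{eq:thermal}.}
We exchange the two directions of the torus, as in modular invariance arguments such as \cite{HKS}. The function $F(L,M)=\log Z_{L,M}-fLM$ is symmetric. Since $M$ is even, $Z_{L,2M}=\sum_j\lambda_j^{2M}\le Z_{L,M}^2$. Iterating this in both variables gives $F\ge0$.

By Step 2, $F(L,M)\le F(L,M')+(M-M')\epsilon_L$ for even $M'\le M$. Hence $F(L+2,L+2)\le F(L,L)+4\epsilon_L$, and so $F(L,L)\le CL^{1-\beta}$. Now take $L=N$ and an even $M'\in[N/4,N/2]$. Then
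\[
F(N,M')\le F(M',M')+N\epsilon_{M'}\le CN^{1-\beta}.
\]
As $Z\ge e^{fN^2}$ and $M-M'\ge N/4$, the left-hand side of \eqref{eq:thermal} is at most
\[
Z\exp\big(F(N,M')+2N\epsilon_N-\tfrac14C_1N^{1-\beta}\big).
\]
It remains to choose $C_1$ large.
\end{proof}

\subsection{The upper bound in Theorem~\ref{thm:flat}}

Momenta $k$ range over $(\frac{2\pi}N\bbZ)^2\cap(-\pi,\pi]^2$. Write $\sigma(x)=h(x+\be_1)-h(x)$ and define
\[
S(k)=\frac1{N^2}\bbE\Big|\sum_xe^{ik\cdot x}\sigma(x)\Big|^2,\qquad\bar S(k_1)=\frac1N\sum_{k_2}S(k).
\]
The expectation is under the unconditioned measure. By Parseval's identity, $\frac1N\sum_{k_1}\bar S(k_1)=1$. Let $\nu$ be the spectral measure of the balanced height function:
\[
\nu(\{k\})=\frac1{N^4}\bbE^0\Big|\sum_xe^{ik\cdot x}h(x)\Big|^2\ \ (k\ne0),\qquad\nu(\{0\})=0 .
\]
Then $V(z)=\int|1-e^{ik\cdot z}|^2\,d\nu(k)$. Put $\mathcal B=[-1,1]^2$.

\begin{proposition}[Infrared bound]\label{prop:IR}
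For large $N$, we have $S(k)\le C$ whenever $|k_1|\le1$. Every event $A$ as in Lemma~\ref{lem:RP}(i) satisfies
\begin{equation}\label{eq:bal}
\bbP[A,W=0]\ge c\,\bbP[A]^8 .
\end{equation}
Moreover, for $k\in\mathcal B\setminus\{0\}$ and $0\le t\le1$,
\begin{equation}\label{eq:IR}
\nu(\{k\})\le\frac C{N^2|k|^2},\qquad\nu(\mathcal B^c)\le C,\qquad\nu(\{|k_1|\le t\}\setminus\mathcal B)\le C\Big(t+\frac1N\Big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:flat}]
Bounded values of $N$ are absorbed in the constant. Otherwise, with $d=d(0,z)\ge2$, \eqref{eq:IR} gives
\[
V(z)\le C+\frac C{N^2}\sum_{k\ne0}\min\{d^2,|k|^{-2}\}\le C\log d.\qedhere
\]
\end{proof}

The proposition follows from two lemmas. The first is a finite-volume form of a familiar consequence of reflection positivity; see for instance \cite{ADC}. In both proofs, for a pair $(j,l)$, we write $\lambda_*$ for whichever of $\lambda_j,\lambda_l$ has the larger modulus, and $\tau\lambda_*$ for the other. Thus $\tau\in[-1,1]$. Pairs with $\lambda_*=0$ do not contribute.

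\begin{lemma}\label{lem:mono}
For fixed $k_2$, $S(k)$ is a non-decreasing function of $|k_1|$.
\end{lemma}

\begin{proof}
Here we regard $T$ as the column-to-column transfer matrix. Let $I_x=\sum_ye^{ik_2y}\sigma(x,y)$, and let $\dot T$ be the transfer matrix with this factor inserted. A reflection exchanging two neighbouring columns changes the sign of the increments between them, so $\dot T^{\mathsf T}=-\dot T$. For $1\le x\le N-1$, we get
\[
\bbE[I_x\bar I_0]=-\frac1Z\tr\big(\dot TT^{x-1}\dot T^*T^{N-x-1}\big)=-\frac1Z\sum_{j,l}|\dot T_{lj}|^2\lambda_j^{x-1}\lambda_l^{N-x-1}.
\]
This is real, and therefore
\[
S(k)-S(0,k_2)=\frac1{NZ}\sum_{j,l}|\dot T_{lj}|^2\lambda_*^{N-2}\sum_{x=1}^{N-1}(1-\cos k_1x)\,\tau^{x-1}.
\]
For $|\tau|<1$, the inner sum equals
\[
\frac{(1-\tau^N)(1+\tau)}{1-\tau}\cdot\frac{1-\cos k_1}{(1-\tau)^2+2\tau(1-\cos k_1)},
\]
which is increasing in $|k_1|$. The cases $\tau=\pm1$ follow by continuity.
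\end{proof}

\begin{lemma}\label{lem:gap}
If $N$ is large and $k$ is at distance at least $1$ from $(0,0)$ and $(\pi,\pi)$, modulo $2\pi$, then $S(k)\le C(\bar S(k_1)+1)$.
\end{lemma}

\begin{proof}
Let $A$ be the operator of multiplication by $\sum_xe^{ik_1x}\sigma(x,0)$. Then $\|A\|\le N$, and $A_{lj}=0$ unless $e^{i(P_j-P_l)}=e^{\pm ik_1}$. We have
\[
S(k)\le\frac1{NZ}\sum_{j,l}|A_{lj}|^2\Big|\sum_{y=0}^{N-1}e^{ik_2y}\lambda_j^y\lambda_l^{N-y}\Big|\le\frac1{NZ}\sum_{j,l}|A_{lj}|^2\lambda_*^N\min\Big\{N,\frac2{|1-\tau e^{ik_2}|}\Big\}.
\]
By \eqref{eq:thermal}, pairs in which neither index is low contribute at most $2N^2e^{-N^{1-\beta}}$.

Consider a pair with a low index and $A_{lj}\ne0$, and suppose that $|1-\tau e^{ik_2}|<\delta\le1/2$. Then $|e^{ik_2}-\sgn\tau|\le2\delta$, and both energies are at most $C_1N^{-\beta}+2\delta$. By \eqref{eq:cone}, $|e^{ik_1}-\sgn\tau|\le C(\delta+N^{-\beta})$. For a small constant $\delta$, this contradicts the assumption on $k$. Hence the pairs with a low index contribute at most
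\[
\frac2{\delta NZ}\sum_{j,l}|A_{lj}|^2(\lambda_j^N+\lambda_l^N)=\frac4\delta\,\bar S(k_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:IR}]
By Parseval's identity, some momentum $K\in[1,2]$ has $\bar S(K)\le C$. For $|k_1|\le1$, the two lemmas give $S(k)\le S(K,k_2)\le C$.

In particular $\bbE[W_2^2]=\bbE[W_1^2]=S(0)\le C$. By Chebyshev's inequality and Lemma~\ref{lem:RP}(i),
\[
\bbP[A]\le CR^{-2}+CR^2\,\bbP[A,W=0]^{1/4}\qquad\text{for all }R\ge1 .
\]
Optimizing in $R$ proves \eqref{eq:bal}. As a special case, $\bbP[W=0]\ge c$. Using also the diagonal symmetry, we obtain
\[
|1-e^{ik_1}|^2\,\nu(\{k\})\le CN^{-2}S(k_1,k_2),\qquad|1-e^{ik_2}|^2\,\nu(\{k\})\le CN^{-2}S(k_2,k_1).
\]
The first bound in \eqref{eq:IR} now follows from $S\le C$ on $\mathcal B$, and the second from Parseval's identity. For the third, Lemma~\ref{lem:gap} gives $\nu(\{k\})\le CN^{-2}(\bar S(k_2)+1)$ when $|k_1|\le1<|k_2|$, and we sum over $k$.
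\end{proof}

\section{From sources and sinks to the lower bound}\label{sec:lower}

Set $\alpha=\min\{\beta,1/6\}$. The lower bound in Theorem~\ref{thm:flat} reduces to the following statement.

\begin{proposition}\label{prop:mass}
There are $c,d_0>0$ such that $\nu(\{cd^{-\alpha}\le|k_1|\le1\})\ge c\log d$ for $d_0\le d\le N$.
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:flat}]
Let $d=d(0,z)\ge2$. By symmetry, assume that $d/2\le z_1\le N/2$. Averaging Lemma~\ref{lem:RP}(ii) over $r$ gives
\[
V(z)\ge\int\Big(1-\frac1{z_1}\sum_{r=1}^{z_1}\cos(2rk_1)\Big)\,d\nu(k).
\]
The integrand is non-negative, and it is at least $1-1/(z_1|\sin k_1|)$. So Proposition~\ref{prop:mass} gives $V(z)\ge c\log d$ once $d\ge d_1$, for some integer $d_1$.

For smaller $d$, we use $V(z)\ge\frac12V(2\be_1)$. If $N\ge4d_1$, the triangle inequality gives $V(2\be_1)\ge d_1^{-2}V(2d_1\be_1)\ge c$. For each of the finitely many other $N\ge4$, we have $V(2\be_1)>0$.
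\end{proof}

\subsection{The switching lemma}

We now orient the two halves of each edge separately, keeping the ice rule and the weights at the vertices. An edge is a \emph{source} if both halves point away from its midpoint, and a \emph{sink} if both point towards it. Sources and sinks are called \emph{defects}. The reflection $\theta$ exchanges them, and \eqref{eq:RP} remains valid for defects away from the cut.

For distinct edges $a,b$ and an event $A$, let $G(a,b;A)$ be the total weight, divided by $Z$, of the configurations in $A$ whose only defects are a source at $a$ and a sink at $b$. We omit $A$ when there is no constraint. Note that $G(a,b)=G(b,a)$. Define $G(aa',bb')$ similarly, with two sources and two sinks. Distances between edges are $\ell^\infty$ distances between midpoints, and
\[
\bar G(n)=\max\{G(a,b):a\text{ and }b\text{ are at distance at least }n\}.
\]

Two configurations $\omega,\omega'$ disagree on $0$, $2$ or $4$ half-edges at each vertex. If they disagree on two, pair these two. If they disagree on four, choose one of the two ways of pairing the incoming with the outgoing half-edges of $\omega$. In the latter case, replace the product of the two vertex weights by
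\[
1-\bc^2/2\ \text{ if the pairing goes straight},\qquad\bc^2/2\ \text{ if it turns}.
\]
Both numbers are positive because $\bc<\sqrt2$. At a vertex of type $\bc$ both pairings turn, and at any other vertex exactly one does. Summing over pairings therefore recovers the weight of $(\omega,\omega')$.

The pairings organize the disagreeing half-edges into \emph{strands}, directed by $\omega$. These are loops, or paths ending at midpoints of defects. \emph{Switching} a strand, or a part of it between two midpoints, means reversing it in both configurations while keeping the pairings. Switching preserves the weight. Indeed, at a vertex with two disagreements it exchanges the two local configurations, and at a vertex with four the weight depends only on the pairing.

Let $\mathbf P$ be the law of two independent samples of $\bbP$ together with their pairings, and let $a\leftrightarrow b$ be the event that $a$ and $b$ lie on the same loop.

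\begin{lemma}[Switching]\label{lem:switch}
Under $\mathbf P$, given everything except the directions of the loops, these directions are independent and uniform. For distinct edges,
\begin{gather}
\mathbf P[a\leftrightarrow b]=2G(a,b)^2,\label{eq:conn}\\
G(aa',bb')\le G(a,b)G(a',b')+G(a,b')G(a',b).\label{eq:gauss}
\end{gather}
\end{lemma}

\begin{proof}
The first statement holds because switching a loop preserves the weight.

For \eqref{eq:conn}, let $\omega$ have source $a$ and sink $b$, and let $\omega'$ have source $b$ and sink $a$. There are two strands from $a$ to $b$. Switching either one gives a pair without defects in which $a\leftrightarrow b$. Every such pair arises exactly once, since the switched arc is the one which now runs from $b$ to $a$ in the first configuration.

For \eqref{eq:gauss}, let $\omega$ have the four defects and let $\omega'$ have none. The strand starting at $a$ ends at $b$ or at $b'$. Switching it moves its two end defects from $\omega$ to $\omega'$, and this map is injective.
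\end{proof}

In particular $G\le1$. Below, $[x,y]$ denotes the vertical edge between the faces $(x,y)$ and $(x+1,y)$.

\subsection{Two estimates on the correlation of defects}

\begin{lemma}[Polynomial lower bound]\label{lem:LSM}
There are $c,n_0>0$ such that $\bar G(n)\ge cn^{-3}$ for $n_0\le n\le N^{1/6}$.
\end{lemma}

\begin{proof}
Put $R=n^5$, $\sigma_j=\sigma(j,0)$ and $U=\exp(\frac{i\pi}R\sum_{j=1}^Rj\sigma_j)$. Replacing each $\sigma_j$ by $\sigma_{j+1}$ turns $U$ into $-U\exp(-\frac{i\pi}R\sum_{j=1}^R\sigma_j)$. By Proposition~\ref{prop:IR} and Parseval's identity, $\bbE[(\sum_{j=1}^R\sigma_j)^2]\le CR$. Translation invariance therefore implies $|\bbE U|\le CR^{-1/2}$.

On the other hand, averaging over the directions of the loops gives
\[
|\bbE U|^2=\mathbf E\prod_{\ell}\cos(2\pi t_\ell),\qquad t_\ell=\sum_{1\le j\le R:\ [j,0]\in\ell}\frac jR\,\sigma_j(\omega).
\]
The product runs over the loops containing one of $[1,0],\dots,[R,0]$, and there are at most $R$ of them.

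Let $A$ be the event that one of these $R$ edges is on the same loop as an edge at distance at least $n$ from it. On $A$, the second edge may be chosen at distance at most $n+1$. So \eqref{eq:conn} gives $\mathbf P[A]\le CRn\,\bar G(n)^2$.

Outside $A$, each loop in the product crosses row $0$ at most $Cn$ times, within an interval of length $2n$, and as often upwards as downwards. Extend the coefficient $j/R$ by $0$ for $j\le0$ and by $1$ for $j>R$; this does not change $t_\ell$ modulo $1$. We see that $t_\ell$ is within $Cn^2/R$ of an integer. The product is then at least $1-Cn^4/R=1-C/n$. Thus $C/R\ge1-C/n-2\mathbf P[A]$, and $\mathbf P[A]\ge1/3$ for large $n$.
\end{proof}

Let $1\le n\le m$, with $m$ even. For $n<r\le2n$, consider the rectangular circuit of faces with corners $(\pm r,0)$ and $(\pm r,-2m)$, oriented clockwise. Let $X_1,X_2,X_3,X_4$ be the sums of the height increments along its top, right, bottom and left sides, averaged over $r$. These are functions of the arrows, so they make sense also when there are defects away from the circuits. Put
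\[
A_i=\{|X_i|\ge1/2\},\qquad p(n,m)=\max_i\bbP[A_i].
\]

\begin{lemma}[Flatness forces decay]\label{lem:decay}
For large $N$ and $n\le m\le N^\alpha$, with $m$ even,
\[
\bar G(4m)\le C\Big(\frac nm\Big)^2\bar G(m)+C\,p(n,m)^{1/4}\,\bar G(n)+Ce^{-N^{1-\beta}} .
\]
\end{lemma}

\begin{proof}
Let $O$ be the operator which reverses the arrow at position $0$ of a row. For $0<y<N$,
\begin{equation}\label{eq:Gspec}
G([0,0],[x,y])=\frac1{2Z}\sum_{j,l}|O_{jl}|^2\cos\big(x(P_j-P_l)\big)\lambda_j^y\lambda_l^{N-y}.
\end{equation}
Define $g(y)=\frac1{2Z}\sum_{j,l}|O_{jl}|^2|\lambda_j|^y|\lambda_l|^{N-y}$. This bounds \eqref{eq:Gspec} from above, with equality when $x=0$ and $y$ is even. The function $g$ is convex and symmetric about $N/2$, hence non-increasing on $(0,N/2]$.

\emph{Step 1: reduction to an axis.}
A source on a horizontal edge can be moved to an adjacent vertical edge. To do so, pick an endpoint $v$, and reverse both the half of the source entering $v$ and a vertical half-edge leaving $v$. The latter exists by the ice rule. This changes one vertex weight, and it is injective once the new position is known. Sinks are treated likewise.

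Two edges at distance at least $4m$ have, after a rotation if needed, vertical distance at least $4m$. After the moves, their vertical distance is at least $4m-1\ge2m$. Hence
\begin{equation}\label{eq:d1}
\bar G(4m)\le Cg(2m).
\end{equation}

\emph{Step 2: a sideways displacement changes little.}
Since $4n$ is even, \eqref{eq:cone} gives $1-\cos(4n(P_j-P_l))\le Cn^2(E_j+E_l)^2$. If $l$ is low, then $mE_l\le C_1$, and so
\[
\big(1-\cos(4n(P_j-P_l))\big)\Big(\frac{\lambda_j}{\lambda_l}\Big)^m\le Cn^2(E_j+E_l)^2e^{-m(E_j-E_l)}\le C\Big(\frac nm\Big)^2 .
\]
For the other $l$, use $\sum_j|O_{jl}|^2=1$ and \eqref{eq:thermal}. From \eqref{eq:Gspec} and $g(m)\le\bar G(m)$, we obtain
\begin{equation}\label{eq:d2}
g(2m)\le G([0,0],[4n,2m])+C\Big(\frac nm\Big)^2\bar G(m)+Ce^{-N^{1-\beta}} .
\end{equation}

\emph{Step 3: a flat surface detects the displacement.}
We first transfer small probabilities to configurations with defects; reflection positivity is used in a similar spirit in \cite{ADHLM}. Suppose that a cut has an event $A$ on one side and edges $a,b$ on the other. Suppose also that the pairs $(a,b)$, $(a,\theta a)$ and $(b,\theta b)$ are each at distance at least $n$. Then \eqref{eq:RP} and \eqref{eq:gauss} give
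\begin{equation}\label{eq:transfer}
G(a,b;A)\le\bbP[A]^{1/2}\big(G(a,b)^2+G(a,\theta a)G(b,\theta b)\big)^{1/2}\le\sqrt{2\,\bbP[A]}\ \bar G(n).
\end{equation}

Write $p=p(n,m)$ and take
\[
a=[0,-m],\qquad b=[0,m],\qquad a'=[4n,-m],\qquad b'=[4n,m].
\]
Cutting along column $2n$ in \eqref{eq:transfer} shows that $G(a',b';A_1)\le\sqrt{2p}\,\bar G(n)$.

When the defects are at $a$ and $b$, each of the circuits surrounds exactly one of them. Then $|X_1+X_2+X_3+X_4|=2$, so $A_1^c$ implies $A_2\cup A_3\cup A_4$. Apply \eqref{eq:transfer} to these three events, cutting along column $n$, row $-2m$ and column $-n$ respectively. This gives $G(a,b;A_1^c)\le3\sqrt{2p}\,\bar G(n)$.

Finally, $A_1$ depends only on arrows in row $0$. Applying \eqref{eq:RP} along this row, separately on $A_1^c$ and on $A_1$, we get
\[
G(a,b')\le\sqrt{G(a,b;A_1^c)\,G(a',b')}+\sqrt{G(a,b)\,G(a',b';A_1)}\le Cp^{1/4}\,\bar G(n).
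\]
The left-hand side equals $G([0,0],[4n,2m])$. Together with \eqref{eq:d1} and \eqref{eq:d2}, this proves the lemma.
\end{proof}

\subsection{Summation over scales}

As with the regular scales of \cite{ADC}, the polynomial lower bound forces $\bar G$ to vary moderately on a positive proportion of scales.

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Fix an integer $q\ge1$ such that $C\,16^{-q}\,4^{20}\le1/4$, where $C$ is the constant of Lemma~\ref{lem:decay}. Let $d$ be large, and set $J=\lfloor\alpha\log_4d\rfloor$ and $u_j=\bar G(4^j)$. The sequence $(u_j)$ is non-increasing and $u_0\le1$. By Lemma~\ref{lem:LSM}, $u_J\ge c\,4^{-3J}$, and hence
\[
\sum_{j<J}\log_4(u_j/u_{j+1})\le4J .
\]
By Markov's inequality, each of the two conditions
\[
u_j\le4^{20}u_{j+1},\qquad u_{j-q}\le4^{20(q+1)}u_{j+1}
\]
fails for at most $J/5$ indices $j\in[q,J-1]$. So at least $J/2$ of these indices satisfy both. Fix one of them, and apply Lemma~\ref{lem:decay} with $m=4^j$ and $n=4^{j-q}$. The first term on the right-hand side is at most $u_{j+1}/4$. So is the last, because $u_{j+1}\ge cN^{-1/2}$. We conclude that $p(n,m)\ge c$. By \eqref{eq:bal}, $\bbE^0[X_i^2]\ge c$ for some $i$.

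Under $\bbP^0$, $X_i$ is the difference between the averages of $h$ on two horizontal segments of $n$ faces, at distance at most $Cn$ from each other. Therefore
\[
c\le\int\min\{1,(nk_1)^{-2}\}\,\min\{1,n^2|k|^2\}\,d\nu(k).
\]
Let $0<\delta<1$. By \eqref{eq:IR}, the region $|k_1|<\delta/n$ contributes at most
\[
C\Big(\frac\delta n+\frac1N\Big)\Big(1+\frac1N\sum_{k_2}\min\{n^2,k_2^{-2}\}\Big)\le C\Big(\delta+\frac nN\Big).
\]
The region $|k_1|>1/(\delta n)$ contributes at most
\[
C\delta^2+\frac CN\sum_{|k_1|>1/(\delta n)}\frac1{n^2|k_1|^3}\le C\delta^2 .
\]
For a small enough constant $\delta$, it follows that
\[
\nu\big(\{\delta/n\le|k_1|\le1/(\delta n)\}\big)\ge c .
\]
Discard the boundedly many indices $j$ for which $n<1/\delta$, and sum over the others. Each momentum belongs to a bounded number of these sets, and all of the sets are contained in $\{\delta d^{-\alpha}\le|k_1|\le1\}$. The mass of the latter set is thus at least $cJ\ge c\log d$.
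\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AD} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43, 1978.

\bibitem{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models. \emph{Ann. of Math.} 194, 2021.

\bibitem{AN} M.~Aizenman and B.~Nachtergaele. Geometric aspects of quantum spin states. \emph{Comm. Math. Phys.} 164, 1994.

\bibitem{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.

\bibitem{Bax} R.~J. Baxter. \emph{Exactly solved models in statistical mechanics}. Academic Press, 1982.

\bibitem{BB} A.~Borodin and A.~Bufetov. An irreversible local Markov chain that preserves the six vertex model on a torus. arXiv:1509.05070.

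\bibitem{CLL} J.-Y. Cai, T.~Liu and P.~Lu. Approximability of the six-vertex model. arXiv:1712.05880.

\bibitem{CEP} H.~Cohn, N.~Elkies and J.~Propp. Local statistics for random domino tilings of the Aztec diamond. \emph{Duke Math. J.} 85, 1996.

\bibitem{DKMO} H.~Duminil-Copin, A.~Karrila, I.~Manolescu and M.~Oulamara. Delocalization of the height function of the six-vertex model. \emph{J. Eur. Math. Soc.} 26, 4131--4190, 2024.

\bibitem{DKKMT} H.~Duminil-Copin, K.~K. Kozlowski, D.~Krachun, I.~Manolescu and T.~Tikhonovskaia. On the six-vertex model's free energy. \emph{Comm. Math. Phys.} 395, 2022.

\bibitem{DKLM} H.~Duminil-Copin, K.~K. Kozlowski, P.~Lammers and I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.

\bibitem{vEL} D.~van Engelenburg and M.~Lis. An elementary proof of phase transition in the planar XY model. \emph{Comm. Math. Phys.} 399, 2023.

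\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.

\bibitem{GMT} A.~Giuliani, V.~Mastropietro and F.~L. Toninelli. Non-integrable dimers: universal fluctuations of tilted height profiles. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{GL} A.~Glazman and P.~Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406, 2025.

\bibitem{GP} A.~Glazman and R.~Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{HKS} T.~Hartman, C.~A. Keller and B.~Stoica. Universal spectrum of 2d conformal field theory in the large $c$ limit. \emph{J. High Energy Phys.}, 2014.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163, 2006.

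\bibitem{KR} A.~N. Kirillov and N.~Yu. Reshetikhin. Exact solution of the integrable XXZ Heisenberg model with arbitrary spin, I. \emph{J. Phys. A} 20, 1987.

\bibitem{LSM} E.~Lieb, T.~Schultz and D.~Mattis. Two soluble models of an antiferromagnetic chain. \emph{Ann. Physics} 16, 1961.

\bibitem{McQ} C.~McQuillan. Approximating Holant problems by winding. arXiv:1301.2880.

\bibitem{Mer} N.~D. Mermin. Crystalline order in two dimensions. \emph{Phys. Rev.} 176, 1968.

\bibitem{NP} M.~Nicoletti and L.~Petrov. Irreversible Markov dynamics and hydrodynamics for KPZ states in the stochastic six vertex model. arXiv:2201.12497.

\bibitem{OAI} OpenAI. The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$. Preprint, github.com/openai/math, September 2026.

\bibitem{OS} S.~Ott and F.~Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804.

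\bibitem{Rig} P.~Rigas. From logarithmic delocalization of the six-vertex height function under sloped boundary conditions to weakened crossing probability estimates for the Ashkin--Teller, generalized random-cluster, and $(q_\sigma,q_\tau)$-cubic models. arXiv:2211.14934.

\bibitem{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

\bibitem{Str} Yu.~G. Stroganov. A new calculation method for partition functions in some lattice models. \emph{Phys. Lett. A} 74, 1979.

\bibitem{Sut} B.~Sutherland. Two-dimensional hydrogen bonded crystals without the ice rule. \emph{J. Math. Phys.} 11, 1970.

\end{thebibliography}

\end{document}
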